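\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem*{theoremI}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}

\title{Smooth varieties fibred by varieties of small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $X\subset\PP^N$ be a smooth complex projective variety fibred
  over a normal variety $Y$ of dimension $m$. Suppose that the general
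  fibre has dimension $d$ and spans a linear space of dimension $d+e$.
  We prove that if $d\geq m+e$ then, after a birational modification
  of $Y$ alone, every fibre is irreducible of dimension $d$, and the
  projective bundle formula holds for $H^k(X)$, $k\leq d-e$. Nothing is
  assumed about the degree or the Kodaira dimension of the fibres. For
  hypersurfaces of any degree we obtain a flat family over a smooth
  base, and the bound cannot be lowered. In the range $d\geq 2m+e$, we
  also extend Ein's theorem on linear spaces with trivial normal bundle
  to non-linear subvarieties.
\end{abstract}

\section*{Introduction}

Let $X\subset \PP^N$ be a smooth complex projective variety of
dimension $n=d+m$, and let $Z\subset X$ be a smooth subvariety of
dimension $d$ which moves in a family with trivial normal bundle. Small
deformations of $Z$ are pairwise disjoint, but their limits need not
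be. For instance, the divisor $\{x_1y_1+\cdots+x_my_m=0\}$ in
$\PP^{m-1}\times\PP^m$ is fibred over $\PP^m$ by linear spaces of
dimension $m-2$, whose limits fill a fibre of dimension $m-1$. We study
the problem of ruling this out when $d$ is large. It has two forms.
\medskip

(A) If $Z$ is a general fibre of a morphism, when are distinct limits
of $Z$ disjoint, so that they are the fibres of an equidimensional
morphism?

(B) If no morphism is given, when is $Z$ a fibre of an equidimensional
morphism? \medskip

For linear spaces the answer goes back to Ein.

\begin{theoremI}[Theorem 1.7 in \cite{Ein}]
  If $Z$ is a linear space with trivial normal bundle and $d\geq m+2$,
  then $X$ is a projective bundle and $Z$ is one of its fibres.
\end{theoremI}

The bound has since been lowered, see \cite{NO}. Beltrametti and
Sommese conjectured that adjunction-theoretic scrolls with $d\geq m-1$
are projective bundles even if the polarisation is only ample
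\cite[Conjecture 14.1.10]{BS}. Results over bases of small dimension,
for scrolls and for quadric fibrations, are in \cite[Chapter 14]{BS},
and H\"oring and Novelli \cite{HN} proved a birational version of the
conjecture. Manifolds swept out by large quadrics, cubics and other
hypersurfaces of low degree were studied in \cite{BI,Wa,Su}, where the
general fibre of the resulting contraction is determined. All these
works depend on $Z$ being covered by lines. To our knowledge (A) and
(B) were open for hypersurfaces of arbitrary degree, and no bound had
been formulated for an arbitrary $Z$.

We show that one invariant is enough: the codimension $e$ of $Z$ in its
linear span. Our main result answers (A).

\begin{theoremI}[Theorems \ref{main} and \ref{embedded}]
  Let $X\subset\PP^N$ be a smooth projective variety and let
  $f:X\to Y$ be a fibration with $\dim Y=m$. Assume that the general
  fibre has dimension $d$, that it spans a linear space of dimension
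  $d+e$, and that
  $$d\geq m+e.$$
  Then $f$ is the composite of a fibration $g:X\to Y_1$, all of whose
  fibres are irreducible of dimension $d$, and of a birational morphism
  $Y_1\to Y$. Moreover $H^k(X)\simeq\bigoplus_{j\geq0}H^{k-2j}(Y_1)$
  for $k\leq d-e$. If $e=1$, then $Y_1$ is smooth and $g$ is a flat
  family of normal hypersurfaces in a $\PP^{d+1}$-bundle.
\end{theoremI}

The modification $Y_1\to Y$ is unavoidable, since $f$ may be composed
with any birational morphism. It is an isomorphism when $f$ has
relative Picard number one. In that case we also find, without any
condition on $m$, that fibres of dimension greater than $d$ occur only
in codimension at least $d-e+1$ (corollary \ref{codim}). Our answer to
(B) is the following.

\begin{theoremI}[Theorem \ref{ein}]
  Let $Z\subset X\subset\PP^N$ be smooth projective varieties, with $Z$
  of dimension $d$ and with trivial normal bundle of rank $m\geq1$.
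  Write $h^0(Z,\cO_Z(1))=d+e+1$. If $d\geq 2m+e$, then $Z$ is a fibre
  of an equidimensional fibration of $X$.
\end{theoremI}

The first theorem fails for $e=1$ and $d=m=3$, and for every $e$ there
is a counterexample with $d=m+e-2$. For $e\geq2$ we do not decide the
case $d=m+e-1$, nor whether $Y_1$ is smooth. We do not expect the bound
of the second theorem to be optimal; for $e=0$ it is weaker than Ein's.
\medskip

Since the fibres may be of general type, we cannot use rational curves.
Nor is there any description of the limits of $Z$, which may be
reducible and non-reduced. In section \ref{cycles} we prove a weak
projective bundle formula which holds for every flat family. It implies
that a variety swept out by limits with large mutual intersections has
a linear section which is rationally equivalent to a combination of
linear sections of single limits. In section \ref{limits} we show that
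this contradicts the relative hard Lefschetz theorem. The argument
gains one dimension when $e=0$, and it allows ample polarisations when
the fibres have degree at most two. The linear case of theorem
\ref{main} thus contains the conjecture of Beltrametti and Sommese
(corollary \ref{adjunction}).

\paragraph{Notations.} We work over $\C$, and varieties are irreducible
and reduced. Chow groups, homology and cohomology have rational
coefficients. A \emph{fibration} is a surjective morphism $f:X\to Y$
with connected fibres, from a smooth projective variety of dimension
$n$ to a normal projective variety of dimension $m$, with $0<m<n$. We
put $d=n-m$. The bundle $\PP(\cE)$ parametrises rank one quotients, and
$h$ stands for $c_1(\cO(1))$ or for the class of a given polarisation.
The empty set has dimension $-\infty$. We set $\eps(e)=e$ for $e\geq1$
and $\eps(0)=-1$.

\section{Cycles on flat families of subschemes of small codimension}
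\label{cycles}

We first express high powers of $h$ on a flat family in terms of cycles
on the base. For families whose fibres have trivial Chow groups in low
dimension, a formula of this shape was proved by Vial \cite{Vi}, by
induction on the dimension of the base. Here a bound on the codimension
of the fibres replaces the assumption on their Chow groups. For a
single smooth fibre, lemma \ref{diag} amounts to the self-intersection
formula used in Hartshorne's proof of Barth's theorem \cite{Ha}.
\medskip

In the next two statements, $T$ is a smooth projective variety of
dimension $\tau$ and $\cE$ is a vector bundle of rank $d+e+1$ on $T$.
We fix a closed subscheme $\cX\subset\PP(\cE)$ such that $\pi:\cX\to T$
is flat, with fibres of pure dimension $d$ and of degree $\delta$. The
ring $CH^*(T)$ acts on $CH_*(\cX)$.

\begin{lemma}\label{diag}
  There are classes $\theta_k\in CH^k(T)$ such that, for all
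  $\alpha\in CH_*(\cX)$,
  $$(\delta h^e+\theta_1h^{e-1}+\cdots+\theta_e)\,\alpha=
  \sum_{a+b+k=d+e}h^b\,\pi^*\big(c_k(\cE^\vee)\,\pi_*(h^a\alpha)\big).$$
\end{lemma}
\begin{proof}
  Let $p_1,p_2$ be the projections of $\cX\times_T\cX$, let
  $h_i=p_i^*h$, and let $Q=\pi^*\cE^\vee/\cO(-1)$. The natural map
  $p_1^*\cO(-1)\to p_2^*Q$ is a section of a vector bundle of rank
  $d+e$, and it vanishes exactly on the diagonal. The top Chern class
  of this bundle is
  $$\xi=\sum_{a+b+k=d+e}h_1^a\,h_2^b\,c_k(\cE^\vee).$$
  By \cite[\S14.1]{Ful}, the class $\xi\cdot p_1^*\alpha$ is the
  push-forward of a class on the diagonal. Its images under $p_{1*}$
  and $p_{2*}$ therefore agree. By flat base change, its image under
  $p_{2*}$ is the right-hand side of the formula.

  For an integer $l$, consider the operation
  $\beta\mapsto\pi_*(h^{d+l}\pi^*\beta)$, performed after an arbitrary
  base change $T'\to T$. It is an operational class of degree $l$ on
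  $T$. As $T$ is smooth, it is given by an element
  $\kappa_l\in CH^l(T)$ \cite[\S17.4]{Ful}. We have $\kappa_0=\delta$
  and $\kappa_l=0$ for $l<0$. Taking $T'=\cX$ gives
  $p_{1*}(h_2^b\,p_1^*\alpha)=\kappa_{b-d}\,\alpha$. Hence
  $p_{1*}(\xi\cdot p_1^*\alpha)$ has the form of the left-hand side.
\end{proof}

\begin{proposition}\label{pbf}
  Let $R\subset\cX$ be a subvariety of dimension $\tau+r$ which
  dominates $T$, and let $0\leq i\leq d$. Assume that $i\leq r-e$ if
  $e\geq1$, and that $i\leq \tau+r$ if $e=0$. Then there are classes
  $w_j\in CH_j(T)$, with $w_\tau$ a positive multiple of $[T]$, such
  that
  $$h^{\tau+r-i}[R]=\sum_{j=0}^{\tau}h^{j+d-i}\,\pi^*w_j
  \quad\text{in } CH_i(\cX).$$
\end{proposition}
\begin{proof}
  Apply lemma \ref{diag} to $\alpha=[R]$. The class $\pi_*(h^a[R])$
  vanishes for $a<r$, is a positive multiple of $[T]$ for $a=r$, and
  has dimension less than $\tau$ for $a>r$. The right-hand side is thus
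  a positive multiple of $h^{d+e-r}\pi^*[T]$, plus terms $h^b\pi^*w$
  with $\dim w<\tau$.

  If $e=0$, multiply the identity by $\delta^{-1}h^{\tau+r-i}$. If
  $e\geq1$, let $s_0+\cdots+s_\tau$, with $s_k\in CH^k(T)$, be the
  inverse of $\delta+\theta_1+\cdots+\theta_e$. Since $CH^k(T)=0$ for
  $k>\tau$, we have in $CH^*(T)[h]$
  $$(s_0h^\tau+\cdots+s_\tau)(\delta h^e+\cdots+\theta_e)=h^{\tau+e}.$$
  It suffices to multiply the identity by
  $h^{r-e-i}(s_0h^\tau+\cdots+s_\tau)$ and to note that
  $s_0=\delta^{-1}$.
\end{proof}

\begin{definition}\label{family}
  Let $X$ be a projective variety with an ample line bundle $L$. A
  \emph{family of type $(d,e)$} in $(X,L)$ consists of a smooth
  projective variety $B$, a vector bundle $\cE$ of rank $d+e+1$ on $B$,
  a closed subscheme $\cX\subset\PP(\cE)$ such that $\pi:\cX\to B$ is
  flat with fibres of pure dimension $d$, and a morphism
  $\mu:\cX\to X$ with $\mu^*L\simeq\cO(1)$.
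\end{definition}

The morphism $(\mu,\pi):\cX\to X\times B$ is then finite. We write
$z_b$ for the cycle $\mu_*[\cX_b]$ and $Z_b$ for its support.

Fix an integer $c$ with $0\leq c\leq d$, and write $b\sim_c b'$ if
$\dim(Z_b\cap Z_{b'})\geq d-c$. This relation is closed, by
semicontinuity of the fibre dimension of $\cX\times_X\cX\to B\times B$.
A point $b_0\in B$ therefore determines an increasing sequence of
closed subsets
$$B_0=\{b_0\},\qquad
B_{l+1}=\{b\in B: b\sim_c b'\text{ for some }b'\in B_l\}.$$
A subset of $B$ is \emph{$c$-linked} if it lies in $B_l$ for some $b_0$
and some $l$. We put $F_l=\mu(\pi^{-1}B_l)$.

The next theorem is an analogue, for cycles of higher dimension, of the
description of one-cycles on a variety connected by chains of rational
curves \cite[IV.3.13.3]{Ko}.

\begin{theorem}\label{chains}
  Let $0\leq i\leq d$ with $i\leq d-c-\eps(e)$. Let
  $\cN_l\subset CH_i(F_l)$ be the span of the classes $h^{d-i}z_b$ for
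  $b\in B_l$. Then for all $\tau\geq0$ and all $w\in CH_\tau(B_l)$,
  $$\rho(w):=\mu_*(h^{\tau+d-i}\,\pi^*w)\in\cN_l.$$
\end{theorem}
\begin{proof}
  We argue by induction on $l$ and, for fixed $l$, on $\tau$. The case
  $\tau=0$, which covers $l=0$, holds by definition. Let $V\subset B_l$
  be a subvariety of dimension $\tau\geq1$.

  The closed set $\{(b,b')\in V\times B_{l-1}:b\sim_c b'\}$ maps onto
  $V$. Choose a subvariety of it which is generically finite onto $V$,
  and let $T$ be a resolution of this subvariety. We get morphisms
  $u_1:T\to V$ and $u_2:T\to B_{l-1}$. Let $\cX_1$ and $\cX_2$ be the
  corresponding pull-backs of $\cX$. All the fibres of
  $$\cX_1\times_{X\times T}\cX_2\longrightarrow T$$
  have dimension at least $d-c$. So the source has a component $R$
  which dominates $T$ and has dimension $\tau+r$, with $r\geq d-c$.

  For $k=1,2$, the projection $R\to\cX_k$ is finite, and proposition
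  \ref{pbf} applies to its image. Indeed $i\leq r-e$ if $e\geq1$, and
  $i\leq r+1\leq r+\tau$ if $e=0$. The two projections induce the same
  map $R\to F_l$. We compute the image of $h^{\tau+r-i}[R]$ in
  $CH_i(F_l)$ through each of them, and use that flat pull-back
  commutes with proper push-forward. This gives
  $$a\,\rho([V])+\rho(w')=\rho(w''),$$
  where $a>0$, $w'$ is a sum of cycles of dimension less than $\tau$ on
  $V$, and $w''$ is a sum of cycles on $B_{l-1}$. By induction
  $\rho(w')$ and $\rho(w'')$ lie in $\cN_l$. Hence so does $\rho([V])$.
\end{proof}

\begin{corollary}\label{swept}
  Let $i$ be as in theorem \ref{chains}. Let $V\subset B_l$ be a
  subvariety and let $R\subset\pi^{-1}(V)$ be a subvariety of dimension
  $\dim V+d$, generically finite over $G=\mu(R)$. Then
  $h^{\dim G-i}[G]\in\cN_l$.
\end{corollary}
\begin{proof}
  The variety $R$ dominates $V$. Apply proposition \ref{pbf}, with
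  $r=d$, to its strict transform over a resolution of $V$, and push
  forward to $F_l$. A positive multiple of $h^{\dim G-i}[G]$ is then a
  sum of classes $\rho(w)$ with $w$ supported on $V$.
\end{proof}

\section{Limits of fibres in a smooth projective variety}
\label{limits}

Let $f:X\to Y$ be a fibration and let $L$ be ample on $X$. A
\emph{model of type $(d,e)$} for $f$ is a family as in definition
\ref{family}, together with a generically finite surjective morphism
$\beta:B\to Y$, such that $\mu$ maps $\cX_b$ isomorphically onto
$f^{-1}(\beta(b))$ for general $b$. By flatness $\cX$ is then integral.
Thus $f\mu=\beta\pi$ and $\mu$ is surjective.

To any family with $\cX$ integral we attach the following objects. The
variety $Y_1$ is the normalisation of the image of the morphism
$B\to\mathrm{Chow}(X)$, $b\mapsto z_b$. The variety $X_1$ is the image
of $\cX$ in $X\times Y_1$, and its projections are
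$$p:X_1\to X,\qquad q:X_1\to Y_1.$$
The fibres of $q$ are the sets $Z_b$; we also write them $Z_t$, for
$t\in Y_1$.

For a model of $f$, the cycle $z_b$ determines $\beta(b)$. By Zariski's
main theorem, $\beta$ factors through a birational morphism
$\sigma:Y_1\to Y$, and $p$ is an isomorphism over the inverse image of
a dense open subset of $Y$. This section is devoted to the following
statement.

\begin{theorem}\label{main}
  Let $f:X\to Y$ be a fibration with a model of type $(d,e)$, and
  assume that $d\geq m+\eps(e)$. Then $p$ is an isomorphism. Hence
  $f=\sigma\circ g$ with $g=q\circ p^{-1}$. All the fibres of
  $g:X\to Y_1$ are irreducible of dimension $d$.
\end{theorem}

\begin{corollary}\label{codim}
  Let $f:X\to Y$ be a fibration with a model of type $(d,e)$. Assume
  that all the curves contracted by $f$ are numerically proportional.
  Then $\{y\in Y:\dim f^{-1}(y)>d\}$ is empty or has codimension
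  greater than $d-\eps(e)$.
\end{corollary}
\begin{proof}
  Let $\Sigma\subsetneq Y$ be the image of the closed set of points of
  $X$ over which $p$ is not an isomorphism. These are the points which
  lie on infinitely many of the cycles $z_b$. Suppose that $\Sigma$ has
  codimension $m'\leq d-\eps(e)$. A general linear section $H\subset Y$
  of dimension $m'$ meets $\Sigma$. By Bertini's theorem,
  $f^{-1}(H)\to H$ is a fibration, with a model over $\beta^{-1}(H)$.
  By theorem \ref{main}, each point of $f^{-1}(H)$ lies on only one of
  the cycles $z_b$. This is a contradiction.

  Let $A$ be a general very ample divisor on $Y_1$. The divisor
  $p_*q^*A$ has degree zero on the curves in a general fibre of $f$,
  hence on all curves contracted by $f$. For $y\notin\Sigma$, the
  morphism $q\circ p^{-1}$ is therefore constant on $f^{-1}(y)$, and
  this fibre has dimension $d$.
\end{proof}

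We begin with the topological input. We then treat problem (B), where
the stronger numerical assumption makes the argument shorter.

\subsection{A consequence of the relative hard Lefschetz theorem}

Let $q:W\to S$ be a surjective morphism of projective varieties, of
dimensions $n=d+m$ and $m$, with $W$ smooth along the general fibre.
Let $h$ be a $q$-ample class, let $K=Rq_*IC_W$, and let $P^b$ be the
perverse cohomology sheaves of $K$. By \cite[6.2.5 and 6.2.10]{BBD}, we
have $K\simeq\bigoplus_bP^b[-b]$, and $h^b:P^{-b}\to P^b$ is an
isomorphism for all $b\geq0$.

Let $U\subset S$ be open in the classical topology and put
$$M^k=IH^k_c(q^{-1}U)=H^{k-n}_c(U,K).$$
Let $\cN\subset M^*$ be the span of the images of the homology groups
of the general fibres over points of $U$. We shall use two cases.
\medskip

$\bullet$ $U=S$. Then $H^a_c(U,P^b)=0$ for $a<-m$, and we put $a_0=-m$.

$\bullet$ $W$ is smooth and $U$ is a small conical neighbourhood of a
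point $y$. Then $M^k=H_{2n-k}(q^{-1}(y))$, and
$H^a_c(U,P^b)=H^a(i_y^!P^b)$ vanishes for $a<0$. We put $a_0=0$.

\begin{lemma}\label{HL}
  Let $s\geq0$. In both cases the following holds. \medskip

  (i) If $s\leq n+a_0-k$, then $h^s:M^k\to M^{k+2s}$ is injective.

  (ii) If $s\leq n+a_0-k$ and $k<2m$, then the only $\gamma\in M^k$
  with $h^s\gamma\in\cN$ is $\gamma=0$.

  (iii) If $k\geq n+m+s$, then $h^s:M^{k-2s}\to M^k$ is surjective.
\end{lemma}
\begin{proof}
  Let $\cF^aM^k$ be the image of
  $H^{k-n}_c(U,{}^p\tau_{\leq k-n-a}K)$. This is a decreasing
  filtration which is preserved by $h$. By the decomposition of $K$,
  $$\mathrm{gr}^a_\cF M^k=H^a_c(U,P^{k-n-a}).$$
  This group vanishes unless $a_0\leq a\leq m$.

  The map $h^s:P^b\to P^{b+2s}$ is split injective for $b\leq-s$, and
  $h^s:P^{b-2s}\to P^b$ is split surjective for $b\geq s$. Under the
  assumption of (i), $h^s$ is therefore injective on each graded piece.
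  Under that of (iii), it is surjective on each graded piece. This
  proves (i) and (iii).

  At a general point $t$, each $i_t^!P^b$ is concentrated in degree
  $m$. Hence $\cN\subset\cF^m$. In (ii), injectivity on graded pieces
  then gives $\gamma\in\cF^mM^k=H^m_c(U,P^{k-n-m})$. Now $k-n-m<-d$, so
  $P^{k-n-m}$ vanishes at a general point of $S$. Its support has
  dimension less than $m$, and it has no compactly supported cohomology
  in degree $m$.
\end{proof}

\subsection{The case of a subvariety with trivial normal bundle}

\begin{theorem}\label{ein}
  Let $Z\subset X\subset\PP^N$ be smooth projective varieties. Assume
  that $Z$ has dimension $d$, that its normal bundle in $X$ is trivial
  of rank $m\geq1$, and that $h^0(Z,\cO_Z(1))=d+e+1$ with
  $d\geq 2m+e$. Then $Z$ is a fibre of a fibration $X\to Y_1$ all of
  whose fibres have dimension $d$.
\end{theorem}
\begin{proof}
  Barth's theorem \cite{Ba} says that a smooth $d$-dimensional
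  subvariety of $\PP^{d+e}$ has the cohomology of $\PP^{d+e}$ in
  degrees at most $d-e$. Hence $H^1(Z,\cO_Z)=0$, and the Hilbert scheme
  of $X$ is smooth of dimension $m$ at $[Z]$. By semicontinuity, a
  general deformation of $Z$ spans a space of dimension at most $d+e$.
  We lower $e$ so that equality holds.

  We resolve this component of the Hilbert scheme, together with the
  rational map which sends a subscheme to its span. This gives a family
  of type $(d,e)$ with $\cX$ integral. Its general member is smooth
  with trivial normal bundle, and $\mu$ is \'etale along it. So a
  general point of $B$ has a classical neighbourhood $\Delta$ such that
  $\mu$ is an open embedding on $\pi^{-1}(\Delta)$.

  We claim that $\mu$ is birational. Otherwise a general point of
  $\mu(\pi^{-1}\Delta)$ lies on a second smooth member $Z'$, spanning a
  $\PP^{d+e}$. The map $Z'\cap\mu(\pi^{-1}\Delta)\to\Delta$ is not
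  constant, so $Z'$ meets two disjoint members of the family. As $X$ is
  smooth, both intersections have dimension at least $d-m$. They are
  disjoint closed subsets of $\PP^{d+e}$, and this is impossible since
  $2(d-m)\geq d+e$.

  Thus $p:X_1\to X$ is birational, and by Zariski's main theorem it is
  an isomorphism over a neighbourhood of a general $Z_t$. It is enough
  to show that $p$ is finite. If not, there is a curve $V\subset B$
  along which $z_b$ is not constant and such that the $Z_b$, $b\in V$,
  have a common point. Any two of them meet in dimension at least
  $d-m$, so $V$ is $m$-linked. A set of dimension $d$ supports only
  finitely many effective $d$-cycles of a given degree. Hence a
  component of $\pi^{-1}(V)$ maps onto a subvariety $G\subset X$ of
  dimension $d+1$.

  Corollary \ref{swept}, with $c=i=m$, gives
  $h^{d+1-m}[G]=\lambda\, h^{d-m}[Z]$ in $H^*(X)$. Taking degrees shows
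  that $\lambda>0$. By the hard Lefschetz theorem on $X$, we get
  $h[G]=\lambda[Z]$. Let $\gamma\in IH^{2m-2}(X_1)$ be the pull-back of
  $[G]$. Then $h\gamma$ is $\lambda$ times the class of a general fibre
  of $q$, and this class is not zero. This contradicts lemma
  \ref{HL}(ii), applied to $q$ with $U=Y_1$, $k=2m-2$ and $s=1$.
\end{proof}

\subsection{Proof of theorem \ref{main}}

We return to a fibration with a model of type $(d,e)$, where
$d\geq m+\eps(e)$. In the last proof we used only that two limits which
meet do so in codimension at most $m$. To reach the better bound, we
look for a subvariety $G$ of dimension $d+c$ which is swept out by
limits meeting in codimension at most $c$, for the \emph{same} integer
$c$. Corollary \ref{swept} then applies in dimensions up to
$d-c-\eps(e)$, and lemma \ref{HL} needs it in dimension $m-c$. The
integer $c$ cancels.

Steps 1 to 3 construct $G$, assuming that $p$ is not an isomorphism.
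Step 4 derives a contradiction, and Step 5 proves irreducibility. We
call a subset of $Y_1$ $c$-linked if its inverse image in $B$ is.
\medskip

\noindent\emph{Step 1. A minimal redundant family.} Say that a
subvariety $\Gamma\subset X_1$ is \emph{full} if
$\dim\Gamma=\dim q(\Gamma)+d$. Say that it is \emph{redundant} if it is
full and $\dim p(\Gamma)<\dim\Gamma$.

Suppose that $p$ is not an isomorphism. As $X$ is smooth, $p$ contracts
a prime divisor of $X_1$. This divisor does not dominate $Y_1$, and the
fibres of $q$ have dimension $d$. It is therefore redundant. Choose a
redundant $\Gamma$ of minimal dimension, and put $V=q(\Gamma)$ and
$G=p(\Gamma)$.

The fibres of $\Gamma\to G$ have positive dimension and embed in $V$.
They all meet the inverse image of a general hyperplane section of $V$.
Some component $\Gamma'$ of this inverse image thus maps onto $G$. It
is full of dimension $\dim\Gamma-1$, so by minimality it is generically
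finite over $G$. Consequently
$$\dim G=\dim\Gamma-1=d+c,\qquad\text{where } c=\dim V-1.$$
Since $\dim\Gamma\leq n-1$, we have $0\leq c\leq m-2$. In particular
$c\leq d$. \medskip

\noindent\emph{Step 2. The variety $V$ is $c$-linked.} This is a
variant of the argument which constructs quotients by chains of cycles
\cite{Ca}. Choose a dense open subset $\Gamma^\circ\subset\Gamma$ which
is smooth of relative dimension $d$ over $V$, and smooth of relative
dimension $1$ over the smooth locus of $G$. If $(x,t)$ and $(x,t')$ lie
in $\Gamma^\circ$, then $Z_t\cap G$ and $Z_{t'}\cap G$ both have
dimension $d$ at the smooth point $x$ of $G$. Hence
\begin{equation}\label{meet}
  \dim(Z_t\cap Z_{t'})\geq d-c.
\end{equation}

Consider the full subvarieties $\Gamma_1\subset\Gamma$ which meet
$\Gamma^\circ$ and for which $q(\Gamma_1)$ is $c$-linked. A component
of a fibre of $\Gamma\to V$ which meets $\Gamma^\circ$ is one of them.
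Take $\Gamma_1$ of maximal dimension. The scheme
$(\Gamma_1\cap\Gamma^\circ)\times_G\Gamma^\circ$ is smooth of relative
dimension $1$ over its first factor. Let $\Omega$ be a component which
contains the diagonal, and let $\Gamma_2\supset\Gamma_1$ be the closure
of its image under the second projection. By \eqref{meet}, and because
the sets $B_l$ are closed, $q(\Gamma_2)$ is $c$-linked.

Let $\Gamma_3$ be the closure of a component of
$q^{-1}(q(\Gamma_2))\cap\Gamma^\circ$ which contains
$\Gamma_2\cap\Gamma^\circ$. Since $\Gamma^\circ\to V$ is smooth,
$\Gamma_3$ is full, and $q(\Gamma_3)=q(\Gamma_2)$. By maximality
$\Gamma_3=\Gamma_2=\Gamma_1$. Thus
$\Omega\subset\Gamma_1\times_G\Gamma_1$, and $\Omega$ dominates
$\Gamma_1$ with fibres of dimension $1$. So $\Gamma_1$ is redundant. By
the minimality of $\Gamma$ we get $\Gamma_1=\Gamma$, and $V$ is
$c$-linked. \medskip

\noindent\emph{Step 3. Reduction to $c\geq1$.} If $c=0$, then $V$ is a
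curve. As $Y_1$ is finite over the Chow variety, $V$ parametrises
infinitely many cycles of the same degree. So some component of
$q^{-1}(V)$ has an image of dimension $d+1$ in $X$. In this case we
replace $\Gamma'$ by this component, $G$ by its image, and $c$ by $1$.

In all cases we now have an integer $c$ with $1\leq c\leq m-1$ and a
full subvariety $\Gamma'$ of dimension $d+c$. The variety $\Gamma'$ is
generically finite over $G=p(\Gamma')$, and $q(\Gamma')$ is $c$-linked.
\medskip

\noindent\emph{Step 4. The class of $G$.} Choose a subvariety
$V'\subset B$ which is generically finite onto $q(\Gamma')$, and a
subvariety $R\subset\pi^{-1}(V')$ which maps onto $\Gamma'$. Then
$\dim R=\dim V'+d=d+c$, and $V'$ lies in some $B_l$. The integer
$i=m-c$ satisfies
$$0\leq i\leq m-1\leq d\qquad\text{and}\qquad i\leq d-c-\eps(e).$$
Since $\dim G-i=n-2i$, corollary \ref{swept} shows that $h^{n-2i}[G]$
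is a combination in $CH_i(F_l)$ of classes $h^{d-i}z_b$, with
$b\in B_l$.

Each $Z_b$ lies in a fibre of $f$, and $b\sim_c b'$ implies that $Z_b$
meets $Z_{b'}$. So $F_l$ lies in a single fibre $f^{-1}(y)$. Let $U$ be
a small conical neighbourhood of $y$. By flatness, each $z_b$ with
$b\in B_l$ is homologous in $f^{-1}(U)$ to a general fibre of $f$. The
class $[G]\in M^{2i}=H^{2i}_c(f^{-1}U)$ therefore satisfies
$h^{n-2i}[G]\in\cN$. As $2i<2m$, lemma \ref{HL}(ii) for $f$ gives
$[G]=0$. This is absurd, since $G$ has positive degree. Hence $p$ is an
isomorphism. \medskip

\noindent\emph{Step 5. Irreducibility.} The fibres of $g$ are the sets
$Z_b$. If $e=0$, then $\cX_b=\PP^d$ and $Z_b$ is irreducible. Let
$e\geq1$, and let $Z'$ be a component of $Z_b$. Apply proposition
\ref{pbf}, with $T=\{b\}$ and $i=m$, to a component of $\cX_b$ above
$Z'$. It shows that $h^{d-m}([Z']-\lambda z_b)=0$ in $H_{2m}(Z_b)$ for
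some $\lambda>0$. Lemma \ref{HL}(i), for $g$ and with $k=2m$ and
$s=d-m$, gives $[Z']=\lambda z_b$ in $H_{2d}(Z_b)$. The components of
$Z_b$ form a basis of this group, so $Z'=Z_b$. \qed

\section{Fibrations which admit a model}

\subsection{Very ample polarisations}

Let $X\subset\PP^N$, and let $f:X\to Y$ be a fibration whose general
fibre spans a $\PP^{d+e}$. Consider the rational map which sends $y$ to
the pair formed by the fibre over $y$ and its span, in the product of
the Hilbert scheme and a Grassmannian. A resolution $B$ of its graph
carries a model of type $(d,e)$. Theorem \ref{main} and corollary
\ref{codim} thus apply to $f$.

\begin{theorem}\label{embedded}
  In this situation, assume that $d\geq m+e$, and let $g:X\to Y_1$ be
  the fibration of theorem \ref{main}. \medskip

  (i) For $k\leq d-e$, the map
  $\bigoplus_j h^jg^*:\bigoplus_{j\geq0}H^{k-2j}(Y_1)\to H^k(X)$ is an
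  isomorphism.

  (ii) If $e=1$, then $Y_1$ is smooth and $X$ is a divisor in a
  $\PP^{d+1}$-bundle over $Y_1$. The scheme-theoretic fibres of $g$ are
  normal hypersurfaces, with singular loci of dimension at most $m-1$.
\end{theorem}
\begin{proof}
  (i) Let $F\subset\PP^{d+e}$ be a fibre of $g$, with its reduced
  structure. The class $\xi$ of lemma \ref{diag} lifts to the
  cohomology of $F\times F$ with support in the diagonal. So for
  $\alpha\in H_*(F)$, the two projections of
  $\xi\cap(\alpha\times[F])$ agree. As in that lemma, this shows that
  $h^eH_*(F)$ lies in the span of the classes $h^j[F]$. By lemma
  \ref{HL}(iii), $H_k(F)=h^eH_{k+2e}(F)$ for $k\leq d-e$. In this range
  $R^kg_*\Q$ is therefore zero for $k$ odd, and constant with basis
  $h^{k/2}$ for $k$ even. The Leray spectral sequence gives (i).

  (ii) Each $\cX_b$ is a hypersurface of degree $\delta\geq2$ in
  $\PP(\cE_b)$, with irreducible support $F=Z_b$. Suppose that $F$ is a
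  linear space. Then $\delta[F]$ is homologous in $X$ to a general
  fibre, which has trivial normal bundle. Evaluating the classes
  $c_j(T_X)h^{d-j}$ on both cycles gives
  $$c(T_X|_F)=\frac{(1+h)^{d+2}}{1+\delta h},\qquad\text{hence}\qquad
  c(N_{F/X})=\frac{1+h}{1+\delta h}.$$
  So $c_d(N_{F/X})\neq0$, although $N_{F/X}$ has rank $m<d$. Therefore
  $F$ is not linear.

  It follows that $\PP(\cE_b)$ is the span of $F$ and that $\cX_b$ is
  the divisor $(\delta/\deg F)F$ in it. Both depend only on the image
  of $b$ in $Y_1$. As $Y_1$ is normal, they descend to a
  $\PP^{d+1}$-bundle $P\subset\PP^N\times Y_1$ and to a flat family of
  hypersurfaces in $P$. This family is integral, so it is the graph of
  $g$. Thus $g$ is flat, and $Y_1$ is smooth because $X$ is.

  Let $S$ be the singular locus of the fibre over $t\in Y_1$. Along
  $S$, the surjection $T_P\to N_{X/P}$ factors through
  $T_tY_1\otimes\cO_S$. The ample line bundle $\cO_S(\delta)$ is thus
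  generated by $m$ sections, and $\dim S\leq m-1\leq d-2$. A
  hypersurface which is smooth in codimension one is normal.
\end{proof}

\subsection{Ample polarisations and fibres of degree at most two}

The linear case of the next lemma is close to the main result of
\cite{HN}.

\begin{lemma}\label{ample}
  Let $f:X\to Y$ be a fibration and let $L$ be ample. If the general
  polarised fibre is $(\PP^d,\cO(1))$, then $f$ has a model of type
  $(d,0)$. If it is a quadric $(Q^d,\cO(1))$, then $f$ has a model of
  type $(d,1)$.
\end{lemma}
\begin{proof}
  Reduced projective schemes with a finite morphism to $X$ and with
  fixed numerical invariants form a proper Deligne--Mumford stack
  \cite{AK}. So there is a smooth projective $B$, generically finite
  over $Y$, over which the family of general fibres extends to a flat
  family $\pi:\cX\to B$ with reduced fibres, finite over $X\times B$.
  Let $Z$ be a fibre of $\pi$. It has pure dimension $d$. Its section
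  by $d-1$ general very ample divisors is a limit of connected curves,
  so $Z$ is connected in codimension one. By semicontinuity,
  $h^0(Z,L)\geq d+L^d$.

  Fujita \cite[Chapter I, \S4]{Fu2} showed that a polarised variety of
  dimension $d$ satisfies $h^0(L)\leq d+L^d$, and that $L$ is very
  ample in case of equality. If $Z$ is irreducible, it is therefore a
  linear space or a quadric.

  Otherwise $Z=Z_1\cup Z_2$, with both components of degree $1$. The
  sections of $L$ on $Z_1$ which vanish on the divisor $Z_1\cap Z_2$
  form a space of dimension at most $1$: for reasons of degree, the
  non-zero ones all have the same divisor on the normalisation. Hence
  $H^0(Z,L)$ has dimension $d+2$ and surjects onto $H^0(Z_2,L)$, and
  $Z_2=\PP^d$. The same holds for $Z_1$. So $L$ maps $Z$ finitely onto
  the union of two distinct hyperplanes of $\PP^{d+1}$. This map is an
  isomorphism, since both schemes are reduced and have the same Hilbert
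  polynomial.

  In all cases $\cE=\pi_*\mu^*L$ is locally free of the required rank
  and commutes with base change. Hence $\cX$ embeds in $\PP(\cE)$.
\end{proof}

\begin{corollary}\label{adjunction}
  Let $f:X\to Y$ be a fibration and let $L$ be ample. If $K_X+(d+1)L$
  is pulled back from $Y$ and $n\geq2m-1$, then $f$ is a projective
  bundle. If $K_X+dL$ is pulled back from $Y$ and $n\geq2m+1$, then all
  the fibres of $f$ are irreducible of dimension $d$.
\end{corollary}
\begin{proof}
  By the Kobayashi--Ochiai theorem, the general fibre is a linear space
  in the first case and a quadric in the second. Lemma \ref{ample} and
  theorem \ref{main} give $f=\sigma\circ g$.

  Suppose that $\sigma$ is not an isomorphism. As $-K_X$ is $f$-ample,
  some extremal ray is contracted by $f$ but not by $g$. Its locus lies
  over the exceptional locus of $\sigma$, so its contraction is
  birational. A non-trivial fibre of this contraction maps finitely to
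  a fibre of $\sigma$, and so has dimension at most $m-1$. But by the
  Ionescu--Wi\'sniewski inequality \cite[Theorem 1.1]{Wi}, such a fibre
  has dimension at least the length of the ray. This length is at least
  $d+1\geq m$ in the first case and at least $d>m$ in the second. Hence
  $\sigma$ is an isomorphism.

  Finally, an equidimensional fibration with general polarised fibre
  $(\PP^d,\cO(1))$ is a projective bundle over a smooth base
  \cite[Lemma 2.12]{Fu1}.
\end{proof}

\subsection{On the numerical assumptions}

\begin{remark}
  For $e=1$, the bound $d\geq m+1$ cannot be lowered. Let $[x:u:v]$,
  with $x\in\C$ and $u,v\in\C^3$, be coordinates on $\PP^6$. Consider
  in $\PP^6\times\C^3$ the equations
  $$u\times v=x^2y,\qquad u\cdot y=v\cdot y=0 .$$
  On the chart $x=1$ they say that $y=u\times v$. On the chart $u_1=1$
  they are equivalent to formulas for $v_2$, $v_3$ and $y_1$ in terms
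  of the other six coordinates, and the remaining charts are similar.
  So they define a smooth sixfold. Its fibre over $y\neq0$ is a smooth
  quadric threefold. Its fibre over $0$ is the cone over
  $\PP^1\times\PP^2$, which has dimension $4$ and has no non-constant
  morphism to a curve.

  For a projective example, let $y$ be a triple of general quadratic
  forms on $\PP^3$, and use the same equations in
  $\PP(\cO(1)\oplus\cO^{\oplus6})$. Here $d=m=3$, and the conclusion of
  theorem \ref{main} fails.
\end{remark}

\begin{remark}
  Take $m=3$ in the example which opens the introduction, and multiply
  the total space by $\PP^e$. The general fibre is the Segre variety
  $\PP^1\times\PP^e\subset\PP^{2e+1}$, and distinct limits meet. So for
  every $e$, theorem \ref{main} fails in an example with $d=m+e-2$.
\end{remark}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{AK} V.~Alexeev and A.~Knutson. Complete moduli spaces of
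  branchvarieties. \emph{J. Reine Angew. Math.} 639, 2010.

\bibitem{Ba} W.~Barth. Transplanting cohomology classes in
  complex-projective space. \emph{Amer. J. Math.} 92, 1970.

\bibit{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne. Faisceaux
  pervers. \emph{Ast\'erisque} 100, 1982.

\bibitem{BI} M.~Beltrametti and P.~Ionescu. On manifolds swept out by
  high dimensional quadrics. \emph{Math. Z.} 260, 2008.

\bibitem{BS} M.~Beltrametti and A.~Sommese. \emph{The adjunction theory
  of complex projective varieties}. De Gruyter, 1995.

\bibitem{Ca} F.~Campana. Cor\'eduction alg\'ebrique d'un espace
  analytique faiblement k\"ahl\'erien compact. \emph{Invent. Math.} 63,
  1981.

\bibitem{Ein} L.~Ein. Varieties with small dual varieties, II.
  \emph{Duke Math. J.} 52, 1985.

\bibitem{Fu1} T.~Fujita. On polarized manifolds whose adjoint bundles
  are not semipositive. In \emph{Algebraic geometry, Sendai 1985}, Adv.
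  Stud. Pure Math. 10, 1987.

\bibitem{Fu2} T.~Fujita. \emph{Classification theories of polarized
  varieties}. Cambridge University Press, 1990.

\bibitem{Ful} W.~Fulton. \emph{Intersection theory}. Second edition,
  Springer, 1998.

\bibitem{Ha} R.~Hartshorne. Varieties of small codimension in
  projective space. \emph{Bull. Amer. Math. Soc.} 80, 1974.

\bibitem{HN} A.~H\"oring and C.~Novelli. Mori contractions of maximal
  length. \emph{Publ. Res. Inst. Math. Sci.} 49, 2013.

\bibitem{Ko} J.~Koll\'ar. \emph{Rational curves on algebraic
  varieties}. Springer, 1996.

\bibitem{NO} C.~Novelli and G.~Occhetta. Projective manifolds
  containing a large linear subspace with nef normal bundle.
  \emph{Michigan Math. J.} 60, 2011.

\bibitem{Su} T.~Suzuki. On manifolds swept out by high dimensional
  hypersurfaces. \emph{J. Pure Appl. Algebra} 219, 2015.

\bibitem{Vi} C.~Vial. Chow groups of smooth varieties fibred by
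  quadrics. Preprint, 2012.

\bibitem{Wa} K.~Watanabe. On projective manifolds swept out by cubic
  varieties. arXiv:1010.2300.

\bibitem{Wi} J.~Wi\'sniewski. On contractions of extremal rays of Fano
  manifolds. \emph{J. Reine Angew. Math.} 417, 1991.

\end{thebibliography}
\end{footnotesize}

\end{document}
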